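\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}

\title[Discrete Hilbert transforms on $\ell^1$]{The discrete Hilbert transforms along the primes and along the powers are not of weak type $(1,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $H$ be the discrete Hilbert transform along the primes, or along the $d$-th powers with $d\ge 3$ odd. These operators are bounded on $\ell^p(\Z)$ for $1<p<\infty$. We settle the endpoint $p=1$ by showing that they are not of weak type $(1,1)$. The same holds for every nondegenerate Calder\'on--Zygmund kernel, along all powers $n^d$ with $d\ge2$ and along all powers of the primes. Consequently, Cotlar's ergodic theorem along these sequences fails in $L^1$, even for convergence in measure.
\end{abstract}

\maketitle

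\section{Introduction and result.}

By the \emph{integer weight} we mean the function $w(n)=1$ on $\Z\setminus\{0\}$. By the \emph{prime weight} we mean the function equal to $\log|n|$ when $|n|$ is prime, and to zero otherwise. Given one of these weights, an integer $d\ge1$ and a kernel $K$, put
\begin{equation}\label{defH}
Hf(x):=\sum_{n\ne0}K(n)\,w(n)\,f(x-n^d)
\end{equation}
for finitely supported $f$ on $\Z$. We take $K$ to be a complex valued $C^1$ function on $\{|t|\ge1\}$ with
\begin{equation}\label{CZ}
|tK(t)|+|t^2K'(t)|\le C_K
\qquad\mbox{and}\qquad
\limsup_{t\to+\infty}|tK(t)|>0 .
\end{equation}
If $d$ is even, then $n$ and $-n$ give the same translate of $f$, so we merge the two terms and assume that $K$ vanishes on the negative half line. The main examples come from $K(t)=1/t$. They include the Hilbert transforms along the cubes and along the primes,
$$
\sum_{n\neq0}\frac{f(x-n^3)}{n}
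\qquad\mbox{and}\qquad
\sum_{p \text{ prime}}\frac{\log p}{p}\,\bigl(f(x-p)-f(x+p)\bigr).
$$
For the squares one may take $K(t)=t^{-1-i}$, $t\ge1$. The operator $H$ is of weak type $(1,1)$ if there is a constant $C$ such that, for all $\lambda>0$ and all finitely supported $f$,
\begin{equation}\label{weak}
\lambda\,\#\{x\in\Z:|Hf(x)|>\lambda\}\le C\|f\|_1 .
\end{equation}

\medskip

\noindent{\bf Theorem.} {\em Let $K$ satisfy \eqref{CZ}. Suppose that $w$ is the integer weight and $d\ge2$, or that $w$ is the prime weight and $d\ge1$. Then $H$ is not of weak type $(1,1)$.}

\medskip

The only case left out, the integer weight with $d=1$, is the classical one. There \eqref{weak} holds as soon as the integrals $\int_{1\le|t|\le R}K$ are bounded. The proof of the theorem also yields the following.

\medskip

\noindent{\bf Corollary.} {\em Under the same hypotheses:

{\rm (a)} $H$ does not map the atomic Hardy space $H^1(\Z)$ boundedly into weak $\ell^1$.

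{\rm (b)} For every aperiodic invertible measure preserving transformation $U$ of a standard probability space $(X,\mu)$, there is an $f\in L^1(\mu)$ for which the sequence
$$
H_Nf:=\sum_{0<|n|\le N}K(n)\,w(n)\,f\circ U^{-n^d}
$$
is not bounded in measure. In particular, it converges neither in measure nor almost everywhere.}

\medskip

For $p>1$, and for kernels with the cancellation just mentioned, these operators are well understood. With the integer weight, boundedness on $\ell^2$ goes back to G. I. Arkhipov and K. I. Oskolkov \cite{AO}. E. M. Stein and S. Wainger \cite{SW} reached $3/2<p<3$, and A. D. Ionescu and Wainger \cite{IW} the full range $1<p<\infty$. Sparse bounds for the cubes are due to A. Culiuc, R. Kesler and M. T. Lacey \cite{CKL}. For the primes, M. Mirek and B. Trojan \cite{MT} proved boundedness on $\ell^p$, together with the almost everywhere convergence of $H_Nf$ for $f\in L^p$, $1<p<\infty$. For powers of integers and of primes this convergence is contained in \cite{MST} and \cite{Tr}. In the classical case, M. Cotlar's theorem \cite{Co} gives convergence for all $f\in L^1$. As far as we know, whether \eqref{weak} holds has remained open, even for the cubes and for the primes. Part (a) should be compared with M. Christ's estimate \cite{Ch} from the parabolic Hardy space into weak $L^1$ for the continuous parabola.

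The closest earlier results concern averages. Z. Buczolich and R. D. Mauldin \cite{BM} proved that the maximal function of the averages along the squares is not of weak type $(1,1)$. P. LaVictoire \cite{LV} extended this to the $d$-th powers and to the primes, and a version for short intervals appears in \cite{FMS}. These theorems depend on positivity and on the freedom to choose a different scale at each point. The operator $H$ offers neither: it dominates no average, and all scales contribute to it at once, with signs. Note also that the averages do converge in $L^1$ norm, so part (b) has no counterpart for them.

Our construction has features in common with J. M. Aldaz's proof \cite{Al} that the weak type $(1,1)$ constants for cubes are unbounded in the dimension. He tests the maximal function on point masses placed on the integer lattice, a configuration considered earlier in \cite{MS}. An average over a cube then factors into one-dimensional averages, and it is large where many coordinates lie in a preferred position. One such level set is too small to be of use, and the bound comes from the union of many sets which hardly overlap. On $\Z$ there is no dimension to increase, but the Chinese remainder theorem provides a substitute. We place the masses on $q\Z$ and let the prime factors of $q$ serve as coordinates. A coordinate is in preferred position when it is a nonzero $d$-th power. Here too a single level set is small, and we accumulate many disjoint ones.

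Unlike those of \cite{Al}, our level sets come from different lattices, at widely separated scales. For this we borrow from \cite{BM} and \cite{LV} the use of thickened power residues, and the device of erasing the function already built on each new level set. The idea of gaining from mass that has had time to spread out is due to D. Ornstein \cite{Or}; see also T. Tao \cite{Ta}. What we add is a way of running such an iteration for a signed operator. We follow the characteristic function of $Hf$, which independent terms cannot increase in modulus, and we allow arbitrary periodic factors in the kernel. As a result, most of the terms never have to be estimated, and the circle method is not needed.

The theorem passes to polynomial curves in higher dimensions having an odd power $n^d$, $d\ge3$, among their coordinates, such as $(n,n^2,n^3)$. It is enough to regard the functions in the last step of the proof as functions of that coordinate, and to cut them off to a large cube. We do not treat a general polynomial in place of $n^d$. The proof uses the fact that $n^d$ takes all its nonzero values modulo a prime equally often, and a typical cubic has no such property.

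\section{Proof.}

We work with stationary random functions on $\Z$ of mean one, and pass to finitely supported functions only at the end. The goal is to make the transform at the origin so spread out that its characteristic function is small at a prescribed small frequency $\tau$.

Suppose that $f$ and $g$ are two examples which are nearly optimal in this respect. We shall find a comb $F$, concentrated near $q\Z$, whose averages along $n^d$ vanish off a sparse set $\Lambda$ and equal one on most of it. The new example is essentially $f1_{\Lambda^c}+gF$. Its transform looks like that of $f$ off $\Lambda$, and like that of $g$ on $\Lambda$, so almost nothing is lost. On the other hand, the averages of $1_\Lambda$ along $n^d$ are small. Hence, seen from a point of $\Lambda$, the mass we added does not cancel the mass we erased. Switching the modification on and off at random then produces an extra independent term, and this improves on $f$ and $g$.

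Accordingly, we first construct the comb. Second, we define the new example and compute its transform. Third, we isolate the independent term. Fourth, we deduce that the optimal value is zero.

\medskip

All our test functions will be real. One of $\operatorname{Re}K$, $\operatorname{Im}K$ satisfies \eqref{CZ}, so we may assume that $K$ is real. Write $k(n):=K(n)w(n)$ and $k(0):=0$. Then $\sum k(n)^2<\infty$, and $n\mapsto n^d$ is injective on $\{k\ne0\}$.

If $\phi:\Z\to\mathbb R$ has period $Q$, let $\langle\phi\rangle$ be its average over all residues modulo $Q$ in the case of the integer weight, and over the reduced residues in the case of the prime weight. This does not depend on the period chosen, and $\langle\phi\psi\rangle=\langle\phi\rangle\langle\psi\rangle$ when $\phi$ and $\psi$ have coprime periods. We have $\sum_{0<n\le X}w(n)\phi(n)=\langle\phi\rangle X+o(X)$; for the prime weight this is the prime number theorem in arithmetic progressions. Partial summation and \eqref{CZ} give, for each fixed $\phi$,
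\begin{equation}\label{equi}
\sum_{X<n\le X'}k(n)\phi(n)=\langle\phi\rangle\int_X^{X'}K(t)\,dt+o(1)
\end{equation}
as $X\to\infty$, uniformly for $X\le X'\le2X$.

Next, there are a number $c_0>0$, an integer $M\ge4$ and an infinite set $\mathcal M$ of positive integers such that, for $m\in\mathcal M$,
\begin{equation}\label{range}
|tK(t)|\ge c_0\quad\mbox{whenever } t\ge1 \mbox{ and } (M-2)m\le t^d\le Mm .
\end{equation}
To see this, pick $t_j\to\infty$ with $|t_jK(t_j)|\ge2c_0$, and note that $|(tK)'|\le C_K/t$. It suffices to take $M$ with $C_K\log\frac{M}{M-3}\le c_0$, and $m=\lceil t_j^d/(M-2)\rceil$ with $j$ large. By continuity, $K$ has constant sign on the interval in \eqref{range}.

Call a random function $g:\Z\to[0,\infty)$ \emph{admissible} if it is stationary and uniformly bounded, if $\E g(0)=1$, and if there is an integer $r(g)\ge1$ such that $\E g(x)g(x')=1$ whenever $|x-x'|\ge r(g)$. The constant $1$ is an example. The covariance matrix of an admissible $g$ has fewer than $2r(g)$ nonzero entries in each row. Hence, with $C_g:=2r(g)\operatorname{Var}g(0)$,
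\begin{equation}\label{bessel}
\E\Bigl|\sum_nk(n)\,a_n\bigl(g(-n^d)-1\bigr)\Bigr|^2\le C_g\sum_nk(n)^2\,\E a_n^2
\end{equation}
for all uniformly bounded real coefficients $a_n$. By conditioning, these may be random, provided the sequence $(a_n)$ is independent of $g$. In particular, for periodic $\phi$ the series
$$
Y(g,\phi):=\sum_nk(n)\,\phi(n)\bigl(g(-n^d)-1\bigr)
$$
converges in $L^2$.

Fix $0<\tau\le1/C_K$ and define
\begin{equation}\label{kappa}
\kappa:=\sup_\Phi\ \inf_{g}\ \max_{\phi\in\Phi}\ \bigl|\E e^{i\tau Y(g,\phi)}\bigr|\in[0,1].
\end{equation}
Here $g$ runs over the admissible functions, and $\Phi$ over the nonempty finite sets of real periodic functions with $\langle\phi\rangle=1$. We shall prove that $\kappa=0$.

\medskip

We begin with the comb. Write $\Z_q:=\Z/q\Z$. Given $F:\Z_q\to\mathbb R$, $\Lambda\subset\Z_q$ and $y\in\Z_q$, define the $q$-periodic functions
$$
F_y(n):=F(y-n^d),\qquad G_y(n):=1_\Lambda(y-n^d).
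$$

\medskip

{\em Claim 1: Let $0<\gamma_0\le1/30$, and let $T$ and $Q$ be positive integers. There exist a modulus $q$ coprime to $Q$, a number $\gamma\in[\gamma_0/(2d),\gamma_0]$, a function $F:\Z_q\to[0,\infty)$ and sets $\Lambda'\subset\Lambda\subset\Z_q$ with the following properties.

{\rm (i)} $\sum_yF(y)\le|\Lambda|$, and $\Lambda$ is a union of at most $q/T$ intervals.

{\rm (ii)} If $y\notin\Lambda$, then $F_y(n)=0$ whenever $k(n)\ne0$.

{\rm (iii)} If $y\in\Lambda'$, then $\langle F_y\rangle=1$ and $0\le\langle G_y\rangle\le1/2$.

{\rm (iv)} $|\Lambda'|\ge\gamma q/2$ and $|\Lambda\setminus\Lambda'|\le17\gamma^2q$.}

\medskip

{\em Proof.} Let $p_0>\max\{2T,Q,(2d/\gamma_0)^2\}$ be large, and let $p_1<p_2<\cdots$ be the primes above $p_0$ which are congruent to $1$ modulo $d$. For $q=p_1\cdots p_j$, let $S\subset\Z_q$ be the group of $d$-th powers of units. It is the product of the corresponding groups $S_{p_i}\subset\Z_{p_i}$, so
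$$
\frac{|S|}{q}=\prod_{i=1}^j\frac{p_i-1}{d\,p_i}.
$$
Each factor is at least $1/(2d)$, and the product tends to zero as $j\to\infty$; for $d=1$ this is the divergence of $\sum1/p$. Take the least $j\ge1$ for which $\gamma:=T|S|/q\le\gamma_0$. Then $\gamma\ge\gamma_0/(2d)$, $q>2T$ and $\gamma^2q\ge1$. If $d\ge2$, then $j\le1+\log_2(T/\gamma_0)$, a bound which does not depend on $p_0$.

Let $\rho$ be the distribution of $n^d$ in $\Z_q$, where $n$ is uniform among all residues (integer weight) or among the reduced ones (prime weight). Thus $\langle F_y\rangle=\rho*F(y)$ and $\langle G_y\rangle=\rho*1_\Lambda(y)$. On $S$ we have $\rho=\theta/|S|$, where $\theta=\prod(1-1/p_i)$ for the integer weight and $\theta=1$ for the prime weight. Let $A$ be the union of $S$ and the set of residues $n^d$ with $w(n)\ne0$. It contains the support of $\rho$. We show that, if $p_0$ is large enough,
\begin{equation}\label{A}
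\theta^{-1}\le1+\gamma,\qquad |A\setminus S|\le\gamma|S|,
\end{equation}
\begin{equation}\label{gauss}
\Bigl|\sum_{s\in\Z_q}\rho(s)e^{2\pi i\xi s/q}\Bigr|\le\gamma\qquad\mbox{for }\xi\in\Z_q\setminus\{0\},
\end{equation}
\begin{equation}\label{pairs}
|S\cap(S+h)|\le2|S|^2/q\qquad\mbox{for }0<|h|<T.
\end{equation}

For the integer weight, $j$ is bounded and $|A|/|S|=\prod(1+d/(p_i-1))$. For the prime weight, $|A\setminus S|\le2j$, while $|S|\ge((p_0-1)/d)^j$. This gives \eqref{A}.

The measure $\rho$ is a product, so the sum in \eqref{gauss} factors over the primes $p$ dividing $q$. Every factor has modulus at most one, and at least one of them comes from a nontrivial character. By the bound $|\sum_{n\bmod p}e^{2\pi i\xi n^d/p}|\le(d-1)\sqrt p$, valid for $p\nmid\xi$, that factor has modulus at most $((d-1)\sqrt p+1)/(p-1)$. This gives \eqref{gauss}.

In \eqref{pairs}, $h$ is not divisible by any prime factor $p$ of $q$. The indicator of $S_p$ is the average of the $d$ multiplicative characters of order dividing $d$, all of them taken to vanish at $0$. Expand $|S_p\cap(S_p+h)|$ accordingly. The pair of principal characters contributes $(p-2)/d^2$. Each of the other pairs gives $d^{-2}$ times a Jacobi sum, of modulus at most $\sqrt p$. (For these bounds on Gauss and Jacobi sums see \cite[Chapter 8]{IR}.) Since $(p-2)/d^2\le|S_p|^2/p$, we get
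$$
|S_p\cap(S_p+h)|\le\frac{|S_p|^2}{p}\Bigl(1+\frac{(d^2-1)\sqrt p}{p-2}\Bigr).
$$
The last factor equals one if $d=1$, and $j$ is bounded if $d\ge2$. Multiplying over $p$ gives \eqref{pairs}.

Now set $I:=\{0,\dots,T-1\}$ and $F:=\theta^{-1}|S|\,1_I$. By \eqref{A}, both $\sum F$ and $|A+I|$ are at most $(\gamma+\gamma^2)q$. Let $\Lambda$ be the union of $A+I$ and an interval, lengthened one point at a time until $|\Lambda|\ge(\gamma+\gamma^2)q$. Then
$$
|\Lambda|\le(\gamma+2\gamma^2)q\le2\gamma q .
$$
The number of intervals used is at most $|A|+1\le(\gamma+\gamma^2)q/T+1\le q/T$. So (i) holds, and (ii) follows from $A+I\subset\Lambda$.

Let $\Lambda'$ be the set of points $y$ which have exactly one representation $y=s+i$ with $s\in S$ and $i\in I$, do not belong to $(A\setminus S)+I$, and satisfy $\rho*1_\Lambda(y)\le1/2$. Then (iii) is immediate. There are $\gamma q$ pairs $(s,i)$. By \eqref{pairs}, at most $2T^2|S|^2/q=2\gamma^2q$ of them share their sum with another pair. By \eqref{A}, $|(A\setminus S)+I|\le\gamma^2q$. Finally, Parseval's identity and \eqref{gauss} give
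$$
\sum_{y\in\Lambda}\rho*1_\Lambda(y)\le\frac{|\Lambda|^2}{q}+\gamma|\Lambda|\le6\gamma^2q ,
$$
so $\rho*1_\Lambda>1/2$ at no more than $12\gamma^2q$ points of $\Lambda$. Therefore $|\Lambda'|\ge(\gamma-15\gamma^2)q$, and (iv) follows.
\qed

\medskip

We turn to the new example. Fix $0<\gamma_0\le1/30$, $\eta>0$ and a set $\Phi$ as in \eqref{kappa}. Let $Q$ be a common period of its members and let $B:=\max_{\phi\in\Phi}\|\phi\|_\infty$. The order of the following choices matters.

First, choose an admissible $f$ with
\begin{equation}\label{optf}
\bigl|\E e^{i\tau Y(f,\phi)}\bigr|\le\kappa+\eta\qquad\mbox{for }\phi\in\Phi .
\end{equation}
Then choose $T$ so large that
\begin{equation}\label{chooseT}
C_fB^2\sum_nk(n)^2\min\{1,3|n|^d/T\}\le\eta^2 ,
\end{equation}
and apply Claim 1. Since $q$ is coprime to $Q$, (iii) shows that $\langle\phi F_y\rangle=1$ for $\phi\in\Phi$ and $y\in\Lambda'$. These products form another finite set of the kind allowed in \eqref{kappa}. So there is an admissible $g$, which we take independent of $f$, with
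\begin{equation}\label{optg}
\bigl|\E e^{i\tau Y(g,\phi F_y)}\bigr|\le\kappa+\eta\qquad\mbox{for }\phi\in\Phi,\ y\in\Lambda'.
\end{equation}
Last, choose $m\in\mathcal M$ with $m\ge T$, sufficiently large in terms of everything above.

Let $a$ be uniformly distributed in $\{0,\dots,Mm-1\}$. Cut $\Z$ into \emph{blocks} $[-a+iMm,-a+(i+1)Mm)$, $i\in\Z$, and cut each block into $M$ consecutive \emph{cells} of length $m$. Give each block a label, uniformly distributed in $\Z_q$, and give each cell a fair bit in $\{0,1\}$. We call $a$, the labels and the bits the \emph{block data}. They are taken mutually independent, and independent of $(f,g)$. For $x\in\Z$, let $y(x)\in\Z_q$ be $x$ plus the label of its block, and let $\epsilon(x)$ be the bit of its cell. The process $(y(x),\epsilon(x))$ is stationary, and the variables $a$, $y(0)$, $\epsilon(0)$ are independent. Define
$$
J(x):=\epsilon(x)1_\Lambda(y(x)),\qquad \Psi(x):=\epsilon(x)F(y(x)),\qquad b:=\E\bigl(J(0)-\Psi(0)\bigr).
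$$
By (i), $b\ge0$. The new example $v$ and its conditional expectation $u$ given the block data are
$$
v:=(1-J)f+\Psi g+b,\qquad u:=1-J+\Psi+b .
$$

\medskip

{\em Claim 2: The functions $u$ and $v$ are admissible. If $m$ is large enough, then for every $\phi\in\Phi$ we have $\|Y(v,\phi)-Z_\phi\|_{L^2}\le2\eta$, where
$$
Z_\phi:=(1-J(0))\,Y(f,\phi)+\epsilon(0)\,Y(g,\phi F_{y(0)})+Y(u,\phi).
$$}

{\em Proof.} Both functions are stationary, bounded, nonnegative and of mean one. Suppose that $|x-x'|\ge\max\{r(f),r(g),Mm\}$. The conditional expectation of $v(x)v(x')$ given the block data is then $u(x)u(x')$. The two points lie in different blocks, so given $a$, the variables $u(x)$ and $u(x')$ are independent and each has mean one. Hence $\E v(x)v(x')=\E u(x)u(x')=1$.

Next, we have
$$
v-1=(1-J)(f-1)+\Psi(g-1)+(u-1).
$$
It follows that $Y(v,\phi)-Z_\phi=R_1+R_2$, where
\begin{align*}
R_1&:=\sum_nk(n)\phi(n)\bigl(J(0)-J(-n^d)\bigr)\bigl(f(-n^d)-1\bigr),\\
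R_2&:=\sum_nk(n)\phi(n)\bigl(\Psi(-n^d)-\epsilon(0)F_{y(0)}(n)\bigr)\bigl(g(-n^d)-1\bigr).
\end{align*}
If $J(x)\ne J(x+1)$, then either $x$ and $x+1$ lie in different cells, or exactly one of $y(x)$ and $y(x)+1$ lies in $\Lambda$. By (i), this has probability at most $1/m+2/T\le3/T$. Thus $\Prob(J(0)\ne J(-n^d))\le3|n|^d/T$, and \eqref{bessel} and \eqref{chooseT} give $\|R_1\|_{L^2}\le\eta$.

If $-n^d$ lies in the same cell as $0$, then $\Psi(-n^d)=\epsilon(0)F_{y(0)}(n)$. The opposite event has probability at most $|n|^d/m$. So, by \eqref{bessel},
$$
\E R_2^2\le C_gB^2\|F\|_\infty^2\sum_nk(n)^2\min\{1,|n|^d/m\},
$$
which is at most $\eta^2$ for large $m$.
\qed

\medskip

The term $Y(u,\phi)$ depends only on the block data. All we need to know about it is that it fluctuates when the origin lies in the good part of the level set. Put
$$
c_1:=\frac{c_0}{3dM},\qquad \delta:=1-\cos\frac{\tau c_1}{2}.
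$$
Since $c_0\le C_K$, we have $0<\delta<1$. Observe that $\delta$ and $M$ depend only on $K$, $d$ and $\tau$.

\medskip

{\em Claim 3: If $m$ is large enough, then for all $\phi\in\Phi$ and $y\in\Lambda'$,
$$
\Bigl|\E\bigl(e^{i\tau Y(u,\phi)}\bigm|\epsilon(0)=1,\ y(0)=y\bigr)\Bigr|\le1-\frac{\delta}{M}.
$$}

{\em Proof.} The origin lies in the last cell of its block exactly when $(M-1)m\le a<Mm$. This has conditional probability $1/M$. It is therefore enough to condition also on such a value of $a$, and to prove the bound $1-\delta$.

Let $\epsilon^*$ be the bit of the first cell of this block. It is still a fair bit, independent of the rest of the block data. Among the $n$ with $k(n)\neq0$, the point $-n^d$ lies in the first cell if and only if $X<n\le X'$, where $X:=(a-m)^{1/d}$ and $X':=a^{1/d}$. For these $n$ we have $y(-n^d)=y-n^d$. Hence $Y(u,\phi)=\epsilon^*D+W$, where $W$ is independent of $\epsilon^*$ and $D$ is the number
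$$
D:=\sum_{X<n\le X'}k(n)\,\phi(n)\bigl(F_y(n)-G_y(n)\bigr).
$$
The modulus of the conditional expectation is thus at most $|\cos(\tau D/2)|$.

We have $X'\le2X$. By \eqref{equi}, (iii) and the coprimality of $q$ and $Q$,
$$
D=\bigl(1-\langle G_y\rangle\bigr)\int_X^{X'}K(t)\,dt+o(1)\qquad\mbox{as }m\to\infty,
$$
uniformly in $a$ and in the finitely many $\phi$ and $y$. The factor in front of the integral lies in $[1/2,1]$. Since $[X,X']$ is contained in the interval of \eqref{range},
$$
\frac{c_0}{dM}\le\frac{c_0}{d}\log\frac{a}{a-m}\le\Bigl|\int_X^{X'}K(t)\,dt\Bigr|\le C_K\log2 .
$$
So $c_1\le|D|\le C_K$ for large $m$. As $\tau C_K\le1$, we conclude that $|\cos(\tau D/2)|\le1-\delta$.
\qed

\medskip

{\em Claim 4: $\kappa=0$.}

\medskip

{\em Proof.} Fix $\phi\in\Phi$ and put $\beta:=\Prob(J(0)=1)=|\Lambda|/(2q)$. We split $\E e^{i\tau Z_\phi}$ into three parts according to the block data, which are independent of $f$ and $g$.

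If $J(0)=0$, then $\epsilon(0)=0$ or $y(0)\notin\Lambda$. In both cases the middle term of $Z_\phi$ vanishes, in the second one by (ii). So $Z_\phi=Y(f,\phi)+Y(u,\phi)$, and by \eqref{optf} this event contributes at most $(1-\beta)(\kappa+\eta)$ in modulus.

If $\epsilon(0)=1$ and $y(0)=y\in\Lambda'$, then $Z_\phi=Y(g,\phi F_y)+Y(u,\phi)$. By \eqref{optg} and Claim 3, each such $y$ contributes at most $(2q)^{-1}(1-\delta/M)(\kappa+\eta)$.

The remaining event has probability $|\Lambda\setminus\Lambda'|/(2q)\le9\gamma^2$.

We add the three parts, using $\gamma/4\le|\Lambda'|/(2q)\le\beta$ and $\gamma_0/(2d)\le\gamma\le\gamma_0$. Together with Claim 2, this gives
$$
\bigl|\E e^{i\tau Y(v,\phi)}\bigr|\le(\kappa+\eta)\Bigl(1-\frac{\delta\gamma_0}{8dM}\Bigr)+9\gamma_0^2+2\tau\eta
\qquad\mbox{for all }\phi\in\Phi .
$$
The function $v$ is admissible, and the right hand side does not depend on $\Phi$. It is therefore an upper bound for $\kappa$. Letting $\eta\to0$, we obtain $\kappa\le72\,dM\gamma_0/\delta$, and $\gamma_0$ can be taken as small as we please.
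\qed

\medskip

{\em Completing the argument.} Let $\phi$ be periodic with $\langle\phi\rangle=1$, let $\lambda\ge C_K$, and take $\tau=1/(4\lambda)$. By Claim 4 there is an admissible $g$ with $\E\cos(\tau Y(g,\phi))\le1/4$. Since $\cos t\ge7/8$ for $|t|\le1/2$, it follows that
\begin{equation}\label{large}
\Prob\bigl(|Y(g,\phi)|>2\lambda\bigr)\ge1/3 .
\end{equation}

Take $\phi=1$, and cut $g$ off to a long interval by setting $f_L:=(g-1)1_{[-2L,2L]}$. Then $\E\|f_L\|_1\le2(4L+1)$. For $|x|\le L$, the variable $Hf_L(x)$ differs from $\sum_nk(n)(g(x-n^d)-1)$ only in terms with $|n|^d>L$, and the latter sum has the law of $Y(g,1)$. By stationarity and \eqref{bessel}, the difference tends to zero in $L^2$ as $L\to\infty$, uniformly in $x$. So for large $L$,
$$
\Prob\bigl(|Hf_L(x)|>\lambda\bigr)\ge1/4\qquad\mbox{for all }|x|\le L .
$$
If \eqref{weak} held, then applying it to $f_L$ and taking expectations would give
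$$
\lambda(2L+1)/4\le2C(4L+1),
$$
whence $C\ge\lambda/16$. Since $\lambda$ is arbitrary, the theorem is proved.

\medskip

For part (a) of the corollary, let $\psi$ be the indicator of the set of $n$ with $n^d\equiv1\pmod{12}$. Then $\langle\psi\rangle\ge1/12$. Take $g$ as in \eqref{large} for $\phi=\psi/\langle\psi\rangle$, and put $f'_L:=f_L1_{12\Z}$. As above, for large $L$ we have $\Prob(|Hf_L'(x)|>\lambda/12)\ge1/4$ at every $x\equiv1\pmod{12}$ with $|x|\le L$. At these points $Hf'_L(x+5)=0$, because no $n$ with $w(n)\ne0$ satisfies $n^d\equiv6\pmod{12}$. Thus the same lower bound holds for the transform of $f_L'-f_L'(\cdot+5)$. This function is a linear combination of translates of the multiple $\delta_0-\delta_{-5}$ of an atom, so its $H^1$ norm is at most an absolute constant times $\|f_L\|_1$. We conclude as before.

For part (b), suppose that $(H_Nf)$ is bounded in measure for every $f\in L^1(\mu)$. By the Banach--Steinhaus theorem, applied to the operators $H_N:L^1(\mu)\to L^0(\mu)$, there is a $\lambda_0$ such that
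\begin{equation}\label{BS}
\mu\{|H_Nf|>\lambda_0\|f\|_1\}\le1/20\qquad\mbox{for all }N\mbox{ and }f .
\end{equation}
Let $\lambda\ge\max\{C_K,40\lambda_0\}$, and take $g$ as in \eqref{large} with $\phi=1$. Choose $N$ so that the sum $Y_N$ of the terms of $Y(g,1)$ with $|n|\le N$ satisfies $\Prob(|Y_N|>\lambda)\ge1/4$. By Rokhlin's lemma there are disjoint sets $E,UE,\dots,U^{L-1}E$, with $L\ge20N^d$, of total measure at least $9/10$. Define a random function $f$ on $X$ by setting $f=g(j)-1$ on $U^jE$, and $f=0$ off the tower. On the levels with $N^d\le j<L-N^d$, whose total measure is at least $4/5$, the value of $H_Nf$ has the law of $Y_N$. Hence
$$
\E\,\mu\{|H_Nf|>\lambda\}\ge1/5 .
$$
But $\E\|f\|_1\le2$, so $\|f\|_1>40$ with probability at most $1/20$. By \eqref{BS}, the same expectation is then at most $1/10$, a contradiction.
\qed

\begin{thebibliography}{FMS}

\bibitem[Al]{Al} J. M. Aldaz, {\em The weak type $(1,1)$ bounds for the maximal function associated to cubes grow to infinity with the dimension}, Ann. of Math. 173 (2011), 1013--1023.

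\bibitem[AO]{AO} G. I. Arkhipov and K. I. Oskolkov, {\em On a special trigonometric series and its applications}, Mat. Sb. 134(176) (1987), 147--157.

\bibitem[BM]{BM} Z. Buczolich and R. D. Mauldin, {\em Divergent square averages}, Ann. of Math. 171 (2010), 1479--1530.

\bibitem[Ch]{Ch} M. Christ, {\em Weak type $(1,1)$ bounds for rough operators}, Ann. of Math. 128 (1988), 19--42.

\bibitem[Co]{Co} M. Cotlar, {\em A unified theory of Hilbert transforms and ergodic theorems}, Rev. Mat. Cuyana 1 (1955), 105--167.

\bibitem[CKL]{CKL} A. Culiuc, R. Kesler and M. T. Lacey, {\em Sparse bounds for the discrete cubic Hilbert transform}, Anal. PDE 12 (2019), 1259--1272.

\bibitem[FMS]{FMS} A. Fragkos, H. Mousavi and A. Stokolosa, {\em Polynomial ergodic averages along short intervals}, arXiv:2608.24831.

\bibitem[IW]{IW} A. D. Ionescu and S. Wainger, {\em $L^p$ boundedness of discrete singular Radon transforms}, J. Amer. Math. Soc. 19 (2006), 357--383.

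\bibitem[IR]{IR} K. Ireland and M. Rosen, {\em A classical introduction to modern number theory}, second edition, Springer, 1990.

\bibitem[LV]{LV} P. LaVictoire, {\em Universally $L^1$-bad arithmetic sequences}, J. Anal. Math. 113 (2011), 241--263.

\bibitem[MS]{MS} M. T. Men\'arguez and F. Soria, {\em Weak type $(1,1)$ inequalities of maximal convolution operators}, Rend. Circ. Mat. Palermo 41 (1992), 342--352.

\bibitem[MST]{MST} M. Mirek, E. M. Stein and B. Trojan, {\em $\ell^p(\Z^d)$-estimates for discrete operators of Radon type: variational estimates}, Invent. Math. 209 (2017), 665--748.

\bibitem[MT]{MT} M. Mirek and B. Trojan, {\em Cotlar's ergodic theorem along the prime numbers}, J. Fourier Anal. Appl. 21 (2015), 822--848.

\bibitem[Or]{Or} D. Ornstein, {\em On the pointwise behavior of iterates of a self-adjoint operator}, J. Math. Mech. 18 (1968/69), 473--477.

\bibitem[SW]{SW} E. M. Stein and S. Wainger, {\em Discrete analogues of singular Radon transforms}, Bull. Amer. Math. Soc. 23 (1990), 537--544.

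\bibitem[Ta]{Ta} T. Tao, {\em Failure of the $L^1$ pointwise and maximal ergodic theorems for the free group}, Forum Math. Sigma 3 (2015), e27.

\bibitem[Tr]{Tr} B. Trojan, {\em Variational estimates for discrete operators modeled on multi-dimensional polynomial subsets of primes}, Math. Ann. 374 (2019), 1597--1656.

\end{thebibliography}

\end{document}
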